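# The Lawson–Simons sphere theorem holds smoothly in every dimension $n\ge 8$

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

Let $M^n$ be a closed connected manifold immersed, with any codimension, in the unit sphere $S^N$. Let $A$ be its second fundamental form and $H=\operatorname{tr}A$.

In 1973 Lawson and Simons [LS] proved that if $n\ge5$ and
$$|A|^2<2\sqrt{n-1},$$
then $M$ is a homotopy sphere. The constant is sharp, since a Clifford product $S^1\times S^{n-1}$ attains it. Their method cannot detect smooth structures. **Must $M$ be diffeomorphic to $S^n$?** This is part of a conjecture of Liu, Xu, Ye and Zhao [LXYZ]. The question concerns $n\ge7$, as there are no exotic spheres in dimensions 5 and 6.

**Previous results.** The following constant bounds on $|A|^2$ were known to give the standard sphere in arbitrary codimension. I quote the literature from memory.

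| Authors | Constant |
|---|---|
| Baker [B], extending Huisken; Xu–Gu | $2$ |
| Langford–Lynch–Nguyen [LLN], $n\ge8$ | $4$ |
| Lei–Xu [LX], $n\ge6$ | $\frac76\sqrt{n-1}$ |
| Pu [P], $n\ge7$ | $\sqrt{2n}$ |

For hypersurfaces, Lei and Xu reached $\frac95\sqrt{n-1}$. Ricci flow theorems for positive isotropic curvature apply only up to the constant $4$. Vogiatzi [V] analysed singularities under a condition weaker than Pu's, to my knowledge without surgery or a diffeomorphism classification.

**New results.** Call a manifold *standard* if each component is diffeomorphic to $S^n$ or to a finite connected sum of copies of $S^{n-1}\times S^1$ and $S^{n-1}\tilde\times S^1$.

> **Theorem A.** If $n\ge8$ and $|A|^2<2\sqrt{n-1}$, then $M$ is diffeomorphic to $S^n$.

> **Theorem B.** Put $b_n=\max\{2\sqrt{n-1},\,2\sqrt{2n}-4\}$ for $n\ge8$, and $b_7=4.63$. If $n\ge7$ and $|A|^2\le b_n$, then $M$ is standard.

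A Clifford product $S^2\times S^{n-2}$ has $|A|^2=2\sqrt{2(n-2)}$, so the constant in Theorem B is within $4$ of optimal.

Theorem A settles the question in every dimension except $7$. There I obtain $4.63$ instead of $2\sqrt6\approx4.90$. I do not prove the stronger assertion of [LXYZ] that the flow converges without surgery.

**Method.** The key idea comes from Lynch and Nguyen [LN]. Quadratic pinching gives a pointwise gradient estimate that survives surgery in any codimension. Surgeries are also separated in spacetime, so their errors are smoothed away before the next one occurs nearby.

We may therefore let necks form, and use preserved conditions that contain the extremal $S^1\times S^{n-1}$. Section 3 constructs such conditions, and Section 4 constructs the corresponding flow with surgery. The bending of necks goes back to Hamilton and Huisken–Sinestrari. The blow-up scheme is modelled on Perelman and Haslhofer–Kleiner.

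**Notation and quoted results.** Throughout, $n\ge7$ and
$$z=\frac{|H|^2}{n},\qquad \phi=|\mathring A|^2=|A|^2-z,\qquad \mathcal R=\frac{\phi}{z},\qquad s_n=\min\Big\{\frac2{n-2},\frac13\Big\}.$$
On $S^{n-k}\times\mathbb R^k$ we have $\mathcal R=k/(n-k)$. Besides standard parabolic theory and comparison geometry, I use two results.

* **Lynch–Nguyen** ([LN, Corollary 1.2], and Theorem 8.1 there for $n=7$). A closed immersed submanifold of Euclidean space with $\phi<s_nz$ is standard. Through $S^N\subset\mathbb R^{N+1}$, a closed immersed submanifold of $S^N$ is therefore standard if
$$\phi<s_n(z+n).\tag{1}$$
* **Lu's inequality** [Lu]. If $B_1,\dots,B_m$ are mutually orthogonal real symmetric matrices with $|B_2|\ge\dots\ge|B_m|$, then
$$\sum_{\beta\ge2}|[B_1,B_\beta]|^2\le|B_1|^2\Big(|B_2|^2+\sum_{\beta\ge2}|B_\beta|^2\Big).$$

## 2. Evolution inequalities

Write $\square=\partial_t-\Delta$. Let $\nu=H/|H|$, or any unit normal where $H=0$, and put $y=|A-\langle A,\nu\rangle\nu|^2$. For mean curvature flow in constant curvature $K\in\{0,1\}$, the standard equations [AB, B] read
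$$\begin{aligned}\tfrac12\square\phi&=-|\nabla\mathring A|^2+\Gamma+(\phi-y)z-nK\phi,\\ \tfrac12\square z&=-\tfrac1n|\nabla H|^2+z(\phi-y+z+nK),\end{aligned}\tag{2}$$
where $\Gamma=\sum_{\alpha,\beta}\big(\langle\mathring A_\alpha,\mathring A_\beta\rangle^2+|[\mathring A_\alpha,\mathring A_\beta]|^2\big)$. The inequality $|\nabla A|^2\ge\frac3{n+2}|\nabla H|^2$ of [AB] gives
$$|\nabla\mathring A|^2\ge\tfrac1n|\nabla H|^2,\qquad|\nabla\mathring A|^2\ge\tfrac12|\nabla A|^2.\tag{3}$$

**Lemma 1.** There is $\tau\in[0,y]$ with $\Gamma\le\phi^2+2\tau(\phi-\tau)$. In particular $\Gamma\le\frac32\phi^2$, which is the Li–Li inequality.

*Proof.* Choose a normal frame diagonalising $(\langle\mathring A_\alpha,\mathring A_\beta\rangle)$, with eigenvalues $\mu_1\ge\mu_2\ge\cdots$. Applying Lu's inequality to each tail $\mathring A_\alpha,\mathring A_{\alpha+1},\dots$ gives
$$\Gamma\le\phi^2+2\sum_\alpha\mu_\alpha\mu_{\alpha+1}\le\phi^2+2\mu_1(\phi-\mu_1).$$
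Take $\tau=\phi-\mu_1$, and note that $\mu_1\ge|\langle\mathring A,\nu\rangle|^2=\phi-y$. ∎

Consequently, if $K=0$, $0\le s\le\frac13$ and $\phi\le sz$, then (2) and (3) give
$$\tfrac12\square(sz-\phi)\ge\tfrac13|\nabla A|^2+(1-3s)yz.\tag{4}$$

**Lemma 2.** Let $\Phi(z,t)$ be smooth, and put $s=\Phi_z$ and $a=\Phi-sz$. Suppose that $s\le1$, that $s+2z\Phi_{zz}\le1$, and that
$$\tfrac12\Phi_t\ge\mathcal G:=a(a-n)+z\,[a(1+s)-2ns]+\tfrac18\big(2a-(1-3s)z\big)_+^2.\tag{5}$$
Then $\phi\le\Phi$ is preserved by smooth closed flows in $S^N$.

The same holds for a continuous $\Phi(z)$ made of finitely many such pieces, provided that near each junction one of the two pieces, extended smoothly, lies above $\Phi$.

*Proof.* Since $|\nabla z|^2\le4z|\nabla H|^2/n$, the gradient terms in $\square(\phi-\Phi)$ are nonpositive by (3). Also
$$2\tau(\phi-\tau)-(1-s)zy\le\tau\big(2\phi-(1-s)z\big)-2\tau^2\le\tfrac18\big(2\phi-(1-s)z\big)_+^2.$$
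Hence
$$\tfrac12\square(\phi-\Phi)\le(\phi-sz)(\phi+z)-n(\phi+sz)+\tfrac18\big(2\phi-(1-s)z\big)_+^2-\tfrac12\Phi_t.$$
The right side is locally Lipschitz in $\phi$, and at $\phi=\Phi$ it equals $\mathcal G-\frac12\Phi_t\le0$. So $\square(\phi-\Phi)\le C|\phi-\Phi|$ on compact time intervals, and $\phi-\Phi-\epsilon e^{2Ct}$ cannot have a first zero. At a junction, apply this argument to the upper piece. ∎

## 3. Preserved conditions containing the Lawson–Simons range

Call $\Phi(z,t)$, defined for $z,t\ge0$, *admissible* if there are $\delta,b>0$ such that:

* **(P1)** The inequality $\phi\le\Phi$ is preserved by smooth closed flows in $S^N$, from any starting time.
* **(P2)** $\Phi\le(s_n-\delta)z+b$.
* **(P3)** For each $t$, either $\Phi\ge(\frac1{n-1}+\delta)z-b$ for all $z$, or $\Phi\le(\frac1{n-1}-\delta)z+b$ for all $z$.
* **(P4)** For large $t$, $\Phi$ is a fixed continuous function of $z$ with $\Phi(0)<2n/3$.

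**Proposition 3.** There is an admissible $\Phi$ such that $|A|^2\le b_n$ implies $\phi\le\Phi(z,0)$.

### Proof for $n\ge9$

Take $\Phi=a(t)+s(t)z$, where
$$\tfrac12\dot a=a(\tfrac32a-n),\qquad\tfrac12\dot s=a(1+s)-2ns,\qquad a(0)=b_n,\quad s(0)=-1.$$
At $t=0$ the condition $\phi\le\Phi$ is exactly $|A|^2\le b_n$. Lemma 2 applies while $s\le\frac13$, because the last term of (5) is then at most $a^2/2$. Since $4<b_n<2n/3$, the function $a$ decreases to $0$.

We claim that $s<\frac2{n-2}$ at all times. Put
$$w=\frac{2-(n-2)s}{n},\qquad \mu(a)=a^{-2}\big(n-\tfrac32a\big)^{4/3}.$$
Then $w(0)=1$ and $\frac12\dot w=4-a-(2n-a)w$, so
$$\frac{d(\mu w)}{da}=\frac{a-4}{a^3}\big(n-\tfrac32a\big)^{1/3}.$$
Thus $\mu w$ is smallest at $a=4$, and the claim is equivalent to
$$\mu(b_n)>\int_4^{b_n}\frac{a-4}{a^3}\big(n-\tfrac32a\big)^{1/3}da.\tag{6}$$
Since $I_0:=\int_4^{b_n}(a-4)a^{-3}da=(b_n-4)^2/(8b_n^2)$, it suffices that
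$$8\big(n-\tfrac32b_n\big)^{4/3}\ge(b_n-4)^2(n-6)^{1/3}.\tag{7}$$

* Suppose $b_n=2\sqrt{2n}-4$. By Bernoulli's inequality the left side of (7) is at least $8n^{1/3}(n-2b_n)=n^{1/3}(b_n-4)^2$.
* Suppose $b_n=2q$ with $q=\sqrt{n-1}\ge3$. Then $d=n-\frac32b_n=q^2-3q+1$ satisfies $d\ge(q-2)^2$ and $8d\ge q^2-5$. This gives (7).
* For $n=9$ we check (6) directly. Here $b_9=4\sqrt2$, $\mu(b_9)>0.0128$ and $0.01072<I_0<0.01073$. Moreover
$$\int_4^{b_9}\frac{a-4}{a^3}\big(9-\tfrac32a\big)da=9I_0-\tfrac32\big(\tfrac12\log2+2^{-1/2}-1\big)<1.5\,I_0.$$
By Hölder's inequality the integral in (6) is less than $1.5^{1/3}I_0<0.0124$.

This proves the claim. Let $T$ be the time at which $a=3$. On $[0,T]$ we have $\dot s>0$ whenever $-1\le s<\frac3{2n-3}$, and $\frac1{n-1}<\frac3{2n-3}<\frac2{n-2}$. We make two modifications.

First, if $s$ reaches $\frac1{n-1}-\delta$, raise it at once to $\frac1{n-1}+\delta$ and continue the ODE. It does not fall below that value on $[0,T]$. For small $\delta$, continuous dependence keeps $s<\frac2{n-2}-\delta$ there.

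Second, for $t\ge T$ use the constants $a=3$ and $s=\max\{s(T),\frac3{2n-3}\}$. These satisfy (5).

Upward jumps do not affect (P1), so the resulting $\Phi$ is admissible.

### Proof for $n=8$ and $n=7$

Let $n=8$. Put $v=\sqrt{4z/3}$ and $\Phi=4+z/3+\psi(v)$, where
$$\psi(v)=\begin{cases}1.292-v^2,&0\le v\le0.28,\\ 1.3704-0.56v,&0.28\le v\le0.7,\\ 1.3704-0.56v+0.12(v-0.7)^2,&0.7\le v\le2.5,\\ 3.6818/(v^2+4),&v\ge2.5.\end{cases}$$
This function is continuous. At the first two junctions it is $C^1$, and the right-hand piece lies above it. At $v=2.5$ the slope drops, so either piece lies above it nearby.

On every piece $\psi'\le0$ and $\psi''\le1$. Hence $\Phi_z\le\frac13$ and $\Phi_z+2z\Phi_{zz}=\frac13+\frac23\psi''\le1$.

Put $m=-v\psi'/2$. Substitution in (5) gives
$$\mathcal G\le G:=-8+(4+v^2)\psi+(10+v^2)m+\tfrac32\psi^2+\tfrac12\psi m+\tfrac18m^2.$$
We check that $G<-0.002$ on each piece. The polynomial coefficients below are exact.

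1. Here $G=-0.328104+4.062v^2+1.125v^4\le G(0.28)=-0.00272832$.
2. Here $G=0.29859424-1.550416v+1.7722v^2-0.28v^3$. It is convex on the interval, with endpoint values $-0.00272832$ and $-0.01435896$.
3. With $x=v-0.7\in[0,1.8]$,
$$G=-0.01435896-0.4073048x+0.664522x^2-0.52612x^3+0.0162x^4.$$
This is at most $-0.014-x(0.40-0.67x+0.49x^2)$, and the quadratic has negative discriminant.
4. Here $0\le m\le\psi\le0.3592$ and $v^2(10+v^2)\le\frac{25}{24}(v^2+4)^2$. So
$$G\le-8+\tfrac{49}{24}(3.6818)+\tfrac{17}8(0.3592)^2<-0.2.$$

To obtain (P2), replace $\Phi$ by $\Phi_\epsilon=\Phi-\epsilon(z+12)$. The pair $(a,s)$ in (5), which is bounded and tends to $(4,\frac13)$ as $z\to\infty$, becomes $(a-12\epsilon,s-\epsilon)$.

The first term of $\mathcal G$ changes by $O(\epsilon)$, and the last does not increase. The middle term changes by $\epsilon z(4-a-12s+12\epsilon)$, which is negative for large $z$. Thus $\mathcal G$ increases by at most $C\epsilon$, uniformly in $z$, and $\Phi_\epsilon$ is admissible for small $\epsilon$.

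The function $\Phi+z=4+v^2+\psi$ is nondecreasing, so it is at least $5.292>2\sqrt7$. Since $z\le|A|^2$, the initial condition holds for small $\epsilon$.

Finally, $\mathcal G$ is homogeneous of degree two in $(a,z,n)$. Hence $\frac78\Phi_\epsilon(\frac87z)$ is admissible for $n=7$, and $\frac78(5.292)>4.63$. ∎

## 4. Surgery

**Proposition 4.** If $\Phi$ is admissible and a closed immersed $M_0\subset S^N$ satisfies $\phi\le\Phi(z,0)$, then $M_0$ is standard.

We may assume $\delta\le\frac1{4n}$. Constants $c,C>0$ may depend on $n,N,\Phi,M_0$, but **never on the parameters $D$ and $r$** introduced below.

### Step 1. Necks and caps

Let $\zeta$ be the smooth function with $\zeta(x)=0$ for $x\le0$ and $\zeta''(x)=e^{-1/x}$ for $x>0$. The *model cap* is
$$\{(p,x)\in\mathbb R^n\times[0,\infty):|p|^2+\zeta(x)=1\}.$$
For $x>0$, the ratio of its axial to its rotational principal curvature is
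$$\frac{\zeta'^2+2|p|^2\zeta''}{\zeta'^2+4|p|^2}\in(0,1].$$
So $\mathcal R<\frac1{n-1}$ for $x>0$, and $\mathcal R=0$ at the tip.

Let $d_0$ be its intrinsic diameter. Fix $L_0>d_0$ such that the volume of $S^{n-1}\times[0,L_0]$ exceeds that of the model cap by at least $2$. Put $L=L_0+10d_0$.

A *neck of radius $r$* is a region of the manifold which, in some normal coordinates of $S^N$ dilated by $1/r$, is parametrised as
$$S^{n-1}\times[-L,L]\ni(\omega,x)\mapsto\big(\sqrt{1+u}\,\omega,\ x,\ u^\perp\big),\qquad\|(u,u^\perp)\|_{C^{10}}\le\varepsilon.$$

*Surgery* replaces the part $|x|\le L_0$ by two closed caps. For the left cap, translate $x=-L_0$ to $x=0$ and replace $(u,u^\perp)$ by $(\chi u-\zeta,\chi u^\perp)$, up to the tip. Here $\chi(x)$ is a cutoff equal to $1$ for $x\le x_0$ and to $0$ for $x\ge2x_0$. The right cap is defined symmetrically.

Fix $x_0$ small, and then $\varepsilon$ small. For all small $r$ the following hold.

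* **(a)** On the neck, $|\mathcal R-\frac1{n-1}|\le\delta/2$. On the neck and the caps, $c\le r|H|\le C$ and $r^{k+1}|\nabla^kA|\le C$ for $k\le8$.
* **(b)** Each cap has diameter at most $2d_0r$, and $\mathcal R\le\delta$ at its tip.
* **(c)** Surgery decreases volume by at least $r^n$.
* **(d)** $\max_{\rm caps}\mathcal R\le\max\{\frac1{n-1},\max_{\rm neck}\mathcal R\}$.

Properties (a)–(c) follow from closeness to the models.

For (d), regard $\mathcal R$ as a smooth function of $(\omega,x,r)$ and the 2-jet of $(u,u^\perp)$. At $r=0$ and the zero jet, $\partial\mathcal R/\partial u_{xx}=n/(n-1)^2>0$. So on $0\le x\le x_0$ surgery changes $\mathcal R$ by at most $-c\zeta''+C(\zeta+\zeta')$, with constants independent of small $x_0$. This is nonpositive, because $\zeta+\zeta'\le2x_0\zeta''$ there. On the compact part $x\ge x_0$ the model has $\mathcal R<\frac1{n-1}$, and this persists for small $\varepsilon$ and $r$.

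Each cap is a standard disc whose boundary parametrisation is that of the neck. Undoing a surgery is therefore a connected sum of two components, or a connected sum with $S^{n-1}\times S^1$ or $S^{n-1}\tilde\times S^1$.

A *$(D,r)$-flow* is obtained from $M_0$ by finitely many repetitions of the following procedure.

1. Flow smoothly until $\max|H|=2D/r$. Call this a *stopping time*.
2. Perform surgery on a possibly empty family of disjoint necks of radius $r$.
3. Delete some components, so that afterwards $\max|H|\le D/r$.

The last repetition may be broken off at any stage. All manifolds that occur, before or after surgery, are called *slices*. We take $D$ large and $r$ small, so that $|H|\le2D/r$ on every slice.

The inequality $\phi\le\Phi$ holds on every slice. In the first case of (P3), the caps satisfy it by (a) and (d). In the second case, (a) shows that no necks of radius $r$ exist.

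### Step 2. Derivative estimates

We show that every slice satisfies
$$|\nabla^kA|\le C(1+|H|)^{k+1},\qquad k\le8.\tag{8}$$
The case $k=1$ follows the argument of [LN, Theorem 4.1].

Put $W=z/2-\phi+b+1$. By (P2), $W$ is comparable to both $1+|H|^2$ and $1+|A|^2$. By (2) and (3),
$$\square W\ge\tfrac12|\nabla A|^2-CW^2.$$
We also have the standard inequalities
$$\square|\nabla^kA|^2\le-2|\nabla^{k+1}A|^2+C|\nabla^kA|^2+C\sum_{i+j+l=k}|\nabla^iA||\nabla^jA||\nabla^lA||\nabla^kA|.$$

Set $G_k=|\nabla^kA|^2/W^{k+1}$. In $\square(|\nabla A|^2/W)$, the terms containing $\nabla^2A$ or $\nabla W$ sum to at most
$$-\frac2W\Big(|\nabla^2A|-\frac{|\nabla A||\nabla W|}W\Big)^2\le0.$$
Dividing once more by $W$ gives
$$\square G_1\le\tfrac2W\langle\nabla W,\nabla G_1\rangle+WG_1(C-G_1).$$
Since $G_1\le C$ on $M_0$ and on new caps, the maximum principle bounds $G_1$.

Now let $k\ge2$ and suppose $G_1,\dots,G_{k-1}\le C$. Then $|\nabla W|^2\le CW^3$ and $|\square W|\le CW^2$. Young's inequality gives
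$$\square G_j\le W\big(-G_{j+1}+C_1(1+G_j)\big),\qquad j=k-1,\,k.$$
Hence $\square\big(G_k+(C_1+1)G_{k-1}\big)\le W(C-G_k)$, which bounds $G_k$ in the same way. This proves (8).

Write $\rho=1/|H|$. Where $|H|\ge1$, (8) implies
$$|\nabla\rho|+|\partial_t\rho^2|+\rho|\nabla\mathcal R|+\rho^2|\partial_t\mathcal R|+\rho^2|\partial_tg|\le C.\tag{9}$$
In particular, consecutive stopping times differ by at least $cr^2/D^2$.

Any point of a slice can be traced backwards until it lies in a newly inserted cap or in $M_0$. Call $(p,t)$ *$\sigma$-clean* if no point of the intrinsic ball $B(p,\sigma\rho)$ comes from a cap inserted during $[t-\sigma^2\rho^2,t]$, where $\rho=\rho(p,t)$.

By (9) there is a fixed $\sigma_1>0$ such that, for $\sigma\le\sigma_1$ and large $|H(p,t)|$, the value of $|H|$ stays within a factor $2$ of $|H(p,t)|$ while this ball is traced back over this interval. Large curvature occurs only after a fixed positive time, since $M_0$ is fixed.

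Interior estimates now give a compactness statement. Rescalings about $\sigma$-clean points with $|H|\to\infty$ subconverge smoothly to a Euclidean flow, on a backward parabolic neighbourhood of size depending only on $\sigma$.

### Step 3. Recent caps persist

This is the separation principle of [LN, Lemma 7.6].

**Claim.** There is $\theta>0$, independent of $D$ and $r$, with the following property. For a time $\theta r^2$ after its insertion, unless its component is deleted, a cap is not cut by another surgery, has diameter at most $3d_0r$, and has $\mathcal R\le2\delta$ at its tip.

By (a), (b) and (9), the two estimates hold for small $\theta$ until the cap first meets the part $|x|\le L_0$ of a neck used in surgery. At that moment the diameter bound would place the whole cap inside that neck. This is impossible, since $\mathcal R\ge\frac1{n-1}-\frac\delta2>2\delta$ on the neck.

### Step 4. The cylindrical estimate

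Fix $D$, and set
$$\beta=\lim_{\Lambda\to\infty}\ \sup\{\mathcal R(p,t): (p,t)\text{ lies in a }(D,r)\text{-flow},\ 1/r\ge \Lambda,\ |H(p,t)|\ge \Lambda\},$$
with $\sup\emptyset=0$.

**Claim.** $\beta\le\frac1{n-1}$.

Suppose otherwise. By (P2), $\frac1{n-1}<\beta<s_n$. Choose points $(p_j,t_j)$ with $r_j\to0$, $|H|\to\infty$ and $\mathcal R\to\beta$.

We may assume these points are $\sigma$-clean for a fixed $\sigma>0$. Indeed, if no subsequence has this property, then (9) produces points on newly inserted caps with $\mathcal R\to\beta$. By (d) and the definition of $\beta$, the necks they replaced contain points with $\mathcal R\to\beta$. These points have $|H|$ comparable to $1/r_j$ and lie in slices just before surgery. The gap between stopping times makes them $(c/D)$-clean, so we use them instead.

The rescaled limit satisfies $\beta z-\phi\ge0$, with equality at the base point. By (4) and the strong maximum principle, $\nabla A\equiv0$ and $y\equiv0$. Thus $A=h\nu$ with $h$ and $\nu$ parallel.

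The Ricci identity and the Gauss equation give $\lambda_i\lambda_j(\lambda_i-\lambda_j)=0$ for the eigenvalues of $h$. Hence $\beta=k/(n-k)$ for an integer $k$, contradicting $\frac1{n-1}<\beta<\frac2{n-2}$.

### Step 5. Limits at the surgery scale

For fixed $D$, take slices of $(D,r_j)$-flows with $r_j\to0$, and base points at which $r_j|H|=n-1$. Dilate by $1/r_j$. By (8), a subsequence converges in pointed $C^9_{\rm loc}$ to a complete connected immersed submanifold $(X,p)$ of $\mathbb R^N$. Call this a *$D$-limit*.

With constants independent of $D$, every $D$-limit satisfies:

* **(X1)** $|H|>0$, $|H(p)|=n-1$, and $|\nabla^kA|\le C|H|^{k+1}$ for $k\le7$.
* **(X2)** $Q:=\frac z{n-1}-\phi\ge0$.
* **(X3)** $|\nabla A|^2\le C|H|^2Q$ wherever $|H|\ge C_0$, for some constant $C_0\ge2n$.

Properties (X1) and (X2) follow from (8), (9) and Step 4.

For (X3), recall that new caps have $r|H|\le C$. So for $C_0$ large, every point with $r|H|\ge C_0/2$ is $\sigma_1$-clean. Near a point $q\in X$ with $|H(q)|\ge C_0$, the limit is therefore the final slice of a smooth flow.

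Rescale so that $|H(q)|=1$. This flow has bounded geometry on a backward neighbourhood of fixed size. There $Q\ge0$ by Step 4, and $\square Q\ge\frac23|\nabla A|^2$ by (4).

Take a cutoff $\eta$ with controlled derivatives, equal to $1$ at $q$ and vanishing near the parabolic boundary. Then $\square(\eta^2|\nabla A|^2)\le C|\nabla A|^2$. For large $C'$, the function $\eta^2|\nabla A|^2-C'Q$ is a subsolution with nonpositive boundary values. This proves (X3).

We also need an algebraic identity. In any orthonormal frame, let $B=(A_{ij})_{i,j\ge2}$. The Euclidean Gauss equation gives
$$\frac2{n-1}\operatorname{Ric}_{11}=Q+\frac{n-2}{n-1}\Big(|A_{11}|^2+2\sum_{j\ge2}|A_{1j}|^2\Big)+|\mathring B|^2.\tag{10}$$
In particular $\operatorname{Ric}\ge\frac{n-1}2Q\ge0$ on $X$.

### Step 6. Bounded curvature at bounded distance

**Claim.** On every $D$-limit, $|H|\le C_R$ on $B(p,R)$, with $C_R$ independent of $D$.

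By (X1), there is a fixed $d>0$ such that $|H|\le2(n-1)$ on $B(p,2d)$ and $\operatorname{vol}B(p,d)\ge c$. Let $q\in B(p,R)$ satisfy $|H(q)|\ge2C_0$.

Write the volume element in polar coordinates at $q$ as $J^{n-1}dx\,d\omega$. The volume bound yields a minimising unit-speed geodesic $\gamma:[0,\ell]\to X$ from $q$ to a point of $B(p,d)$, with $d\le\ell\le R+d$ and $J(\ell)\ge c_R$. Along it,
$$J''\le-\frac{\operatorname{Ric}(\gamma',\gamma')}{n-1}J,\qquad J(0)=0,\quad J'(0)=1.$$
Concavity gives $J(x)\ge c_Rx$. The identity $J(\ell)=\ell+\int_0^\ell(\ell-x)J''\,dx$ then gives
$$\int_0^{\ell-d}x\operatorname{Ric}(\gamma',\gamma')\,dx\le C_R.$$

Let $f=\log\max\{|H|/C_0,1\}$ along $\gamma$. Then $f(\ell-d)=0$. By (X3) and (10), $f'^2\le C\operatorname{Ric}(\gamma',\gamma')$ almost everywhere.

By (X1), $|H|\ge|H(q)|/2$ on $[0,x_1]$, where $x_1=c/|H(q)|<\ell-d$. The Cauchy–Schwarz inequality now yields
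$$\log\frac{|H(q)|}{2C_0}\le\int_{x_1}^{\ell-d}|f'|\,dx\le C_R\Big(\log\frac\ell{x_1}\Big)^{1/2}\le C_R\big(1+\log|H(q)|\big)^{1/2}.$$
This bounds $|H(q)|$.

### Step 7. Necks separate high curvature from low curvature

**Claim.** There is $D$ such that the following holds for all small $r$. At any stopping time of a $(D,r)$-flow, perform surgery on a maximal disjoint family of necks of radius $r$. Then no resulting component contains both a point with $|H|\ge D/r$ and a point with $|H|\le1/(Dr)$.

Maximal families exist and are finite, since each neck has volume at least $r^n$.

Suppose the claim fails. Then for each large $D$ there are counterexamples with $r_j\to0$. Join the two points by a minimising geodesic in the slice after surgery, and choose $p_j$ on it with $r_j|H(p_j)|=n-1$. Pass to a $D$-limit $X_D$.

In the limit $j\to\infty$, the rescaled distances from $p_j$ to both endpoints are bounded below by quantities tending to infinity with $D$. For the low-curvature endpoint this follows from (9). For the high-curvature endpoint it follows from Step 6.

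By Step 6 and (X1), the $X_D$ subconverge in $C^8_{\rm loc}$ as $D\to\infty$. The limit is complete, has $Q\ge0$, and contains a line. The Cheeger–Gromoll theorem provides a parallel unit vector field $e$.

Since $\operatorname{Ric}(e,e)=0$, identity (10) gives $A=(g-e^\flat\otimes e^\flat)\xi$ for a normal field $\xi$. The Codazzi equation forces $\xi$ to be parallel, and $|\xi|=1$ at the base point. So the limit is the unit cylinder $S^{n-1}\times\mathbb R$.

Choose a diagonal sequence of counterexamples, at times $t_j$, whose rescalings converge to this cylinder in $C^8_{\rm loc}$. Fix $R$. For large $j$, the ball $B(p_j,Rr_j)$ meets no cap inserted during $[t_j-\theta r_j^2,t_j]$. Otherwise Step 3 would put a point with $\mathcal R\le2\delta$ in $B(p_j,(R+3d_0)r_j)$, where $\mathcal R\to\frac1{n-1}$.

The points of these balls are therefore $\sigma$-clean for a fixed $\sigma$, and interior estimates make the convergence smooth. So $p_j$ lies on a neck of radius $r_j$ that was already present before surgery.

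Every surviving point of a neck in the chosen family is within $2Lr_j$ of a new cap. Taking $R$ large, the neck through $p_j$ is disjoint from that family. This contradicts maximality.

### Step 8. Proof of Proposition 4

Fix $D$ as in Step 7. By (P2), we can take $r$ so small that $|H|>1/(Dr)$ implies (1).

By (P2), the smooth flow continues as long as $|H|<2D/r$. At each stopping time, perform surgery on a maximal disjoint family of necks. Then delete every component on which $|H|>1/(Dr)$ everywhere. The deleted components are standard by the Lynch–Nguyen theorem. By Step 7 the others satisfy $|H|<D/r$, so the $(D,r)$-flow continues.

Volume does not increase under the flow, so (c) allows only finitely many surgeries. A stopping time without surgery deletes at least one component. Hence there are finitely many stopping times.

Any component left after the last one flows forever, with $A$ and all its derivatives bounded. Since $\iint|H|^2<\infty$, interpolation gives times $t_i\to\infty$ at which $H\to0$ in $C^2$. The quantity $\partial_t\phi$ is linear in $H$ and $\nabla^2H$ with bounded coefficients, so it also tends to zero at these times.

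At a maximum point of $\phi$, equation (2) and Lemma 1 therefore give
$$\phi\big(n-\tfrac32\phi\big)\le o(1).$$
By (P4), $\limsup\max\phi<2n/3$ along $t_i$. Thus $\max\phi\to0$, and (1) eventually holds. These components are standard too.

Undoing the finitely many surgeries shows that $M_0$ is standard. ∎

## 5. Proofs of the theorems

Theorem B follows from Propositions 3 and 4.

For Theorem A, the Gauss equation and the Cauchy–Schwarz inequality give, in any orthonormal frame,
$$\operatorname{Ric}_{11}=n-1+\Big\langle A_{11},\sum_{i\ge2}A_{ii}\Big\rangle-\sum_{j\ge2}|A_{1j}|^2\ \ge\ n-1-\frac{\sqrt{n-1}}2|A|^2>0.$$
By Myers' theorem, $\pi_1(M)$ is finite. By Theorem B, $M$ is standard, and each sphere-bundle summand would contribute a free factor $\mathbb Z$ to $\pi_1(M)$. So there are none, and $M$ is diffeomorphic to $S^n$. ∎

**Why dimension 7 remains.** Lemma 1 is sharp, so where $H=0$ the reaction term in (2) can equal $\phi(\frac32\phi-n)$. The method therefore needs $b_n<2n/3$. For $n\ge7$, the inequality $2\sqrt{n-1}<2n/3$ fails only at $n=7$.
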